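\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
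\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Spec}{Spec}

\title{Singularities admitting finite endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 32S05, 14B05; Secondary 37F99, 14E30.}
\keywords{Finite endomorphisms, log canonical singularities, complements.}

\begin{document}

\begin{abstract}
We show that a normal complex singularity $(X,0)$ with a finite superattracting endomorphism carries a divisor $\Delta\geq 0$ such that $(X,\Delta)$ is log canonical. The same holds for an isolated normal singularity with any non-invertible finite endomorphism. This extends Wahl's theorem to all dimensions with no hypothesis on $K_X$, and answers a question stated by Broustet and Gongyo. The proof also shows that every normal projective variety with an int-amplified endomorphism is of Calabi--Yau type.
\end{abstract}

\maketitle

\section{Introduction}

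Let $(X,0)$ be a normal complex singularity. Most of its self-maps say nothing about its geometry, but two families of them are very restrictive. The first consists of the contracting automorphisms. They force $(X,0)$ to be quasi-homogeneous, by Favre and Ruggiero \cite{FR} in dimension $2$ and by Morvan \cite{Mor} in general. The second consists of the finite endomorphisms of degree at least $2$. Wahl \cite{Wah} showed that a normal surface singularity with such a map is log canonical.

We study Wahl's theorem in higher dimension. When $K_X$ is $\QQ$-Cartier, it was extended to isolated singularities by Boucksom, de Fernex and Favre \cite{BdFF}, and to endomorphisms of algebraic varieties by Broustet and H\"oring \cite{BH}. However $K_X$ need not be $\QQ$-Cartier, as toric singularities show. The expected conclusion is then that $(X,0)$ is of \emph{log canonical type}, see definition \ref{def:type}. Only numerical substitutes were available: the vanishing of a volume \cite{BdFF}, and valuative log canonicity \cite{Yos1}. Zhang \cite{Zha1} found an isolated singularity of volume zero which is not of log canonical type. Whether a non-invertible finite endomorphism of an isolated singularity does produce a log canonical boundary is asked in \cite[\S1]{BG}. The answer was known for maps which are \'etale in codimension one \cite{Zha2}. We give it in general, and we also treat arbitrary singular loci:

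\begin{mainthm}\label{thm:A}
Let $(X,0)$ be a normal complex singularity and $f:(X,0)\to(X,0)$ a finite endomorphism. Assume that one of the following holds:
\begin{enumerate}
\item $f$ is superattracting, that is, its differential at $0$ is nilpotent;
\item the singularity is isolated and $f$ is not invertible.
\end{enumerate}
Then there is an effective $\QQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\QQ$-Cartier and $(X,\Delta)$ is log canonical.
\end{mainthm}

In case (1), $\Delta$ is a finite combination of forward images of the ramification divisor. For a non-isolated singularity it is not enough that $f$ be non-invertible: consider $(x,z)\mapsto(x,z^2)$ on $X'\times\CC$, with $X'$ arbitrary. Cones over abelian varieties show that log canonical cannot be improved to klt. Case (2) follows from case (1) and a rigidity statement, where $\ord$ is the order of vanishing at $0$.

\begin{mainthm}\label{thm:B}
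Let $f$ be a non-invertible finite endomorphism of an isolated normal singularity which is not of klt type. Then there are $q>1$ and $C>0$ such that
$$C^{-1}q^k\ord(g)\leq\ord(g\circ f^k)\leq Cq^k\ord(g)$$
for all $k\geq1$ and all non-zero $g\in\OO_{X,0}$. In particular $f$ is superattracting.
\end{mainthm}

Broustet and Gongyo also conjectured that a normal projective variety with a polarized endomorphism is of Calabi--Yau type \cite[Conjecture 1.2]{BG}. Yoshikawa \cite{Yos2} recently proved this for varieties which are $\QQ$-Gorenstein or of klt type. He allows \emph{int-amplified} maps, those for which $f^*H-H$ is ample for some ample $H$. Our method needs no hypothesis on the singularities.

\begin{mainthm}\label{thm:C}
Let $X$ be a normal complex projective variety with an int-amplified endomorphism. Then there is an effective $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\QQ0$.
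\end{mainthm}

The proof in \cite{Yos2} constructs birational models on which $f$ remains a morphism. This is not available for germs, since a finite map of a cusp can act on the dual graph by an irrational rotation \cite{GR}. We separate the dynamics from the birational geometry instead, and argue in two steps. Let $d$ be the degree of $f$ and $R_f$ its ramification divisor. We first show that the infinite sum $\sum_{j\geq1}d^{-j}f^j_*R_f$ behaves like a log canonical boundary, see theorem \ref{thm:series}. The key point is that the normalized push-forward by $f$ contracts multiplicities, which we obtain from Mather discrepancies. We then show that \emph{any} log canonical boundary with countably many components can be replaced by a finite one, see theorem \ref{thm:finite}. This second statement involves no endomorphism.

The series above appears in \cite{Yos2} for projective $\QQ$-Gorenstein pairs, together with the idea of correcting its partial sums by finitely many terms. The averaging of boundaries behind it is that of Fujino and Gongyo \cite{FG}. Our use of bounded complements to confine valuations to finitely many cones is modelled on Xu's work \cite{Xu2} on the Jonsson--Musta\c{t}\u{a} conjecture. We also adapt Kawakita's proof of inversion of adjunction \cite{Kaw}. As the germs need not be algebraic, we rely on Fujino's analytic minimal model theory, in the form recalled in subsection \ref{ssect:MMP}.

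Section 2 fixes the notation and lists the results that we quote. Section 3 constructs the infinite boundary and proves theorem \ref{thm:B}. Section 4 makes the boundary finite, and section 5 deduces theorems \ref{thm:A} and \ref{thm:C}.

\section{Preliminaries}

Throughout, $(X,0)$ is a normal singularity of dimension $n\geq2$, since normal curves are smooth. Its local ring is $(\OO,\fm)$, and $\ord(g)=\max\{j: g\in\fm^j\}$. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Models and valuations}

A \emph{model} is a normal integral scheme $F$ projective over $\Spec\OO$, not necessarily dominant. We identify it with a germ of analytic space along its compact fibre $F_0$ over $0$. All modifications and resolutions are projective. We write $N^1(F)$ for the space of $\RR$-Cartier divisors modulo numerical equivalence $\equiv$ on the curves of $F_0$. It has finite dimension, and we fix a norm on it.

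A \emph{divisorial valuation} is a positive multiple of $\ord_E$, for a prime divisor $E$ over $F$. The log discrepancy function of a pair $(F,\Delta)$ is $A_{F,\Delta}$, and $A_F=A_{F,0}$. We use the words log canonical (lc) and klt as in \cite{KM}, also when $\Delta$ is not effective. An \emph{lc place} is a divisor with log discrepancy $0$. A \emph{stratum} of a simple normal crossing (snc) divisor is a connected component of an intersection of some of its components.

\begin{definition}[Log canonical type]\label{def:type}
The singularity $(X,0)$ is of \emph{log canonical type} (resp.\ \emph{klt type}) if there is an effective $\QQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\QQ$-Cartier and $(X,\Delta)$ is lc (resp.\ klt).
\end{definition}

We need the following facts from \cite[\S\S3--5]{JM}. Let $F$ be a smooth model. The function $A_F$ extends to the real valuations having a center on $F$, and it is lower semicontinuous for pointwise convergence. Let $E$ be an snc divisor on a resolution of $F$, containing the exceptional locus. For each valuation $v$, there is a unique valuation $\rho v$ which is monomial along the smallest stratum containing the center of $v$, and agrees with $v$ on the components of $E$. It satisfies
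\begin{equation}\label{eq:retr}
A_F(v)\geq A_F(\rho v),\quad\text{with equality only if } v=\rho v.
\end{equation}

For an effective divisor $D$ on $F$, let $\mu(D)$ be its largest multiplicity at a point of $F_0$.

\begin{lem}\label{lem:mult}
Let $F$ be a smooth model.
\begin{enumerate}
\item We have $v(D)\leq\mu(D)A_F(v)$ for all effective $D$ and all divisorial $v$.
\item There are finitely many divisorial valuations $v_l$ centered in $F_0$ such that, for all effective $D$, we have $\mu(D)\leq C\big(\|[D]\|+\sum_lv_l(D)\big)$.
\item If $F\to X$ is a resolution, then $v(g)\leq CA_F(v)\ord(g)$ for all non-zero $g\in\OO$ and all divisorial $v$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point is the Izumi--Skoda inequality \cite[Proposition 5.10]{JM}. If $F=F_0$, the second holds because multiplicities are bounded by the degree. Otherwise we blow up, which does not decrease $\mu$, and assume that $F_0$ is an snc divisor $\sum G_l$. Write $D=D'+\sum\ord_{G_l}(D)G_l$. At a point of $G_l$, the multiplicity of $D'$ is at most the degree of $D'|_{G_l}$. This degree is a linear function of $[D]$ and of the numbers $\ord_{G_{l'}}(D)$, which proves (2). Finally $\dv(g)\equiv0$, and $v_l(g)\leq C\ord(g)$ by Izumi's theorem \cite{Izu,Ree}. This gives (3).
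\end{proof}

\subsection{Results from minimal model theory}\label{ssect:MMP}

The relative Kawamata--Viehweg vanishing theorem, the negativity lemma and the Koll\'ar--Shokurov connectedness lemma hold for projective morphisms of analytic spaces \cite{Nak,Fuj1}. We also use the five statements below. In (M2) and (M4), $(Y,y)$ is a klt analytic germ with maximal ideal $\fn$.

\smallskip\noindent\textbf{(M1)} There is a modification $\pi:Y\to X$ such that $Y$ is $\QQ$-factorial and klt, and $K_Y$ is nef on $Y_0$. One runs the minimal model program from a resolution \cite[Theorem 1.7]{Fuj1}.

\smallskip\noindent\textbf{(M2)} The log canonical threshold of an $\fn$-primary ideal is computed by a \emph{Koll\'ar component}. This is a prime divisor $S$, centered at $y$, which is the whole exceptional locus of a modification $Y'\to Y$ with $(Y',S)$ plt and $-S$ ample. The proof is that of \cite[Lemma 1]{Xu1}: a tie-breaking on a log resolution, followed by the extraction of one divisor. For analytic germs the extraction is given by \cite[Theorems 1.7 and 1.8]{Fuj1} in place of \cite{BCHM}.

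\smallskip\noindent\textbf{(M3)} There is an integer $N_0$, depending only on the dimension, with the following property \cite[Theorem 1.7]{Bir}. If $(S,B)$ is a projective klt pair with coefficients in $\{1-1/m:m\geq1\}$ and $-(K_S+B)$ is ample, then there is $B^+\geq B$ with $(S,B^+)$ lc and $N_0(K_S+B^+)\sim0$.

\smallskip\noindent\textbf{(M4)} Let $J\subset\RR_{>0}$ satisfy the descending chain condition. There is $\delta>0$ such that, for every $\RR$-Cartier divisor $\Gamma$ with coefficients in $J$, the pair $(Y,\Gamma)$ is lc at $y$ as soon as $(Y,(1-\delta)\Gamma)$ is. This is the ACC for log canonical thresholds \cite{HMX}, \cite[Theorem 1.6]{Fuj2}.

\smallskip\noindent\textbf{(M5)} Let $Y\to X$ be a modification and $\Gamma$ an effective $\QQ$-divisor with $(Y,\Gamma)$ lc and $K_Y+\Gamma\equiv0$. Then $K_Y+\Gamma\sim_\QQ0$ near $Y_0$. Indeed, the first Chern class of $K_Y+\Gamma$ is torsion on $Y_0$, so this divisor is numerically trivial on all nearby fibres. Pass to a dlt blow-up \cite[Theorem 1.21]{Fuj1}. By Gongyo's theorem \cite{Gon}, the divisor is torsion on the general fibres of each lc stratum. It is therefore nef and log abundant, hence semiample by \cite[Theorem 1.4]{Fuj3}.

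\section{The ramification series}\label{sect:series}

In this section $f$ is a finite endomorphism of $(X,0)$ of degree $d$. We let $P=d^{-1}f_*$ act on divisors.

\begin{definition}[Countable boundary]\label{def:countable}
Let $Y\to X$ be a modification with $Y$ klt. A \emph{countable boundary} on $Y$ is a sequence $(c_i,D_i)_{i\geq1}$, where $c_i>0$ and $D_i\geq0$ is a $\QQ$-Cartier $\QQ$-divisor, such that:
\begin{itemize}
\item $\sum_ic_iv(D_i)\leq A_Y(v)$ for all divisorial $v$;
\item $\sum_ic_i\|[D_i]\|<\infty$, and $[K_Y]+\sum_ic_i[D_i]=0$ in $N^1(Y)$.
\end{itemize}
\end{definition}

The $D_i$ are germs along $Y_0$, and need not be defined on a common neighbourhood of it. Our aim is the following result.

\begin{thm}\label{thm:series}
Let $f$ be superattracting and let $\pi:Y\to X$ be as in {\rm(M1)}. Then $Y$ carries a countable boundary whose members are exceptional divisors and the strict transforms of the $P^jR_f$, $j\geq1$.
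\end{thm}

We first describe how $f$ acts on discrepancies. We then prove that $P$ contracts multiplicities, and obtain the boundary as a limit of averages.

\subsection{Averaging a boundary}

For a non-zero meromorphic $n$-form $\omega$ on $X$ and $v=t\ord_E$, set $A_\omega(v)=t(1+\ord_E\omega)$. Write $f_*w(g)=w(g\circ f)$. Then
$$A_{g\omega}(v)=A_\omega(v)+v(g)\qquad\text{and}\qquad A_{f^*\omega}(w)=A_\omega(f_*w),$$
the second identity being the ramification formula.

Let $N_k$ be the norm of the field extension defined by $f^k$. Given a divisorial valuation $v$, extend it to a Galois closure. The $d^k$ embeddings of the extension then give divisorial valuations $w_1,\dots,w_{d^k}$, possibly with repetitions, such that $f^k_*w_j=v$. We call them the \emph{preimages} of $v$ by $f^k$. They satisfy $v(N_kg)=\sum_jw_j(g)$.

\begin{lem}\label{lem:average}
Let $\omega$ be a meromorphic $n$-form such that $\Delta_0=-\dv(\omega)$ is effective, and set
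$$\Delta_k=\sum_{j=1}^kP^jR_f+P^k\Delta_0.$$
Then $d^k(K_X+\Delta_k)\sim0$, and $A_{X,\Delta_k}(v)=d^{-k}\sum_jA_\omega(w_j)$, where the $w_j$ are the preimages of $v$ by $f^k$.
\end{lem}

\begin{proof}
Take $K_X=\dv(\omega)$ and write $\omega=h\cdot(f^k)^*\omega$. Then $K_X=\dv(h)+(f^k)^*K_X+R_{f^k}$. We have $R_{f^k}=\sum_{j<k}(f^j)^*R_f$, so applying $P^k$ gives $d^k(K_X+\Delta_k)=-\dv(N_kh)$. Therefore
$$A_{X,\Delta_k}(v)=A_\omega(v)+d^{-k}v(N_kh)=d^{-k}\sum_j\big(A_{(f^k)^*\omega}(w_j)+w_j(h)\big)=d^{-k}\sum_jA_\omega(w_j).\qedhere$$
\end{proof}

\subsection{Contraction of multiplicities}

\begin{definition}[Mather log discrepancy, see \cite{dFEI}]
We let $\hA(v)$ be the minimum of $A_\omega(v)$ over the non-zero forms $\omega=dg_1\wedge\dots\wedge dg_n$ with $g_i\in\OO$.
\end{definition}

This family of forms is stable under $f^*$. Its members are holomorphic on any resolution $W$, so $\hA\geq A_W>0$. Together with lemma \ref{lem:mult}, this gives
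\begin{equation}\label{eq:mather}
\hA(w)\leq\hA(f_*w)\qquad\text{and}\qquad v(g)\leq C\hA(v)\ord(g).
\end{equation}

\begin{prop}\label{prop:contract}
If $f$ is superattracting, there is $\theta<1$ such that, for all $k$, all non-zero $g\in\OO$ and all divisorial $v$,
$$d^{-k}v(N_kg)\leq C\theta^k\hA(v)\ord(g).$$
\end{prop}

\begin{proof}
Set $\|g\|=\sup_vv(g)/\hA(v)$. By \eqref{eq:mather} we have $\|g\|\leq C\ord(g)$, and every preimage $w_j$ of $v$ satisfies
\begin{equation}\label{eq:all}
w_j(g)\leq\|g\|\,\hA(v).
\end{equation}
In particular $\|N_1g\|\leq d\|g\|$. We show that one preimage does much better.

Let $\kappa_k$ be the largest integer with $(f^k)^*\fm\subset\fm^{\kappa_k}$. It tends to infinity because $f$ is superattracting. Fix a prime divisor over $X$ centered at $0$, and let $o$ be its valuation. The characteristic polynomial of $g$ for $f^k$ gives a relation
$$g^{d^k}+\sum_{i=1}^{d^k}(b_i\circ f^k)\,g^{d^k-i}=0,\qquad b_i\in\OO.$$
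Hence some $b_i\neq0$ satisfies $o(b_i\circ f^k)\leq i\,o(g)$, and so
$$\kappa_k\ord(b_i)\leq i\,o(g)\leq i\,\hA(o)\|g\|.$$
Up to sign, $b_i$ is the $i$-th elementary symmetric function of the conjugates of $g$. It follows that
$$\min_jw_j(g)\leq\frac{v(b_i)}{i}\leq\frac{C\hA(v)\ord(b_i)}{i}\leq\frac{C}{\kappa_k}\|g\|\,\hA(v),$$
where $C$ does not depend on $k$, $v$ or $g$.

Fix $k$ with $C/\kappa_k\leq1/2$. Using \eqref{eq:all} for the other preimages, we get $\|N_kg\|\leq(d^k-\frac12)\|g\|$ for all $g$. Since $N_{k+l}=N_k\circ N_l$, the result follows by iteration.
\end{proof}

\subsection{Passing to the limit}

\begin{lem}\label{lem:class}
Let $Y\to X$ be a $\QQ$-factorial modification. There are finitely many divisorial valuations $v_l$ such that $\|[D]\|\leq C\sum_lv_l(g)$ whenever $g\in\OO$ is non-zero and $0\leq D\leq\dv_Y(g)$.
\end{lem}

\begin{proof}
It is enough to bound $|D\cdot\Gamma|$ for one curve $\Gamma\subset Y_0$. Choose a resolution $\tau:W\to Y$ and a prime divisor $G\subset W$ with $\tau(G)=\Gamma$. Let $\gamma$ be the class of a complete intersection curve in the projective variety $G$, so that $\tau_*\gamma$ is a positive multiple of $\Gamma$. The divisor $\tau^*D-\ord_G(D)G$ is effective and does not contain $G$, so its degree on $\gamma$ is non-negative. Hence $D\cdot\Gamma\geq-C\ord_G(D)\geq-C\ord_G(g)$. The same inequality for $\dv_Y(g)-D\equiv-D$ gives the upper bound.
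\end{proof}

\begin{proof}[Proof of theorem \ref{thm:series}]
Let $\omega$ and $\Delta_k$ be as in lemma \ref{lem:average}. Choose $g\in\OO$ non-zero such that $\dv(g)\geq\Delta_0+R_f$ and $g\omega$ is holomorphic on a resolution. Then $A_\omega(w)\geq-w(g)$ for all $w$. By lemma \ref{lem:average} and proposition \ref{prop:contract},
\begin{equation}\label{eq:almost}
A_{X,\Delta_k}(v)\geq-d^{-k}v(N_kg)\geq-C\theta^k\hA(v).
\end{equation}
Let $B_k$ and $G_k$ be the strict transforms on $Y$ of $P^kR_f$ and $P^k\Delta_0$. Both are at most $d^{-k}\dv_Y(N_kg)$. By lemma \ref{lem:class}, their classes have norm $O(\theta^k)$.

Write $K_Y+\Gamma_k=\pi^*(K_X+\Delta_k)$. As $K_Y$ is nef, the negativity lemma shows that $\Gamma_k$ is effective. If $E_1,\dots,E_m$ are the exceptional divisors, we thus have
$$\Gamma_k=\sum_{j=1}^kB_j+G_k+\sum_le_{k,l}E_l,\qquad0\leq e_{k,l}\leq1+C\theta^k,$$
the upper bound coming from \eqref{eq:almost}. Along a subsequence, $e_{k,l}$ tends to a limit $e_l$. Passing to the limit in $K_Y+\Gamma_k\equiv0$ and in \eqref{eq:almost}, we find
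$$[K_Y]+\sum_{j\geq1}[B_j]+\sum_le_l[E_l]=0\qquad\text{and}\qquad\sum_{j\geq1}v(B_j)+\sum_le_lv(E_l)\leq A_Y(v).$$
The pairs $(1,B_j)$ and the pairs $(e_l,E_l)$ with $e_l>0$ form the required boundary.
\end{proof}

\subsection{Isolated singularities}

\begin{proof}[Proof of theorem \ref{thm:B}]
Let $\omega_1,\dots,\omega_r$ be meromorphic $n$-forms whose duals generate $\OO_X(-K_X)$, and set $A^-=\max_iA_{\omega_i}$. Let $W\to X$ be a resolution which is an isomorphism over $X\setminus\{0\}$. The fractional ideal $\sum_i\OO_W(\dv_W\omega_i)$ is trivial outside $W_0$, so $A^-(v)\geq A_W(v)-Cv(\fm)$. If $A^-(v)\leq0$, then $v(\fm)>0$, and lemma \ref{lem:mult}(3) gives
\begin{equation}\label{eq:bounded}
v(\fm)\ord(g)\leq v(g)\leq Cv(\fm)\ord(g)\qquad\text{for all }g\neq0.
\end{equation}

Fix $k\geq1$ and let $m=d^k\geq2$. There is a divisorial $v$ such that $A_{X,\Delta}(v)\leq0$ for every effective $\Delta$ with $m(K_X+\Delta)\sim0$. Otherwise, by Bertini's theorem on a log resolution of the module $\OO_X(-mK_X)$, a general section $s$ of this module would give a klt pair $(X,\frac1m\dv s)$. Taking $\Delta=-\dv(\omega_i)$ shows that $A^-(v)\leq0$.

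Let the $w_j$ be the preimages of $v$ by $f^k$, and let $\omega$ be dual to a general linear combination of the generators. Then $A_\omega(w_j)=A^-(w_j)$ for all $j$. By lemma \ref{lem:average}, some preimage $w$ satisfies $A^-(w)\leq0$. Thus \eqref{eq:bounded} holds for both $v$ and $w$. Since $v(g)=w(g\circ f^k)$, the number $t_k=v(\fm)/w(\fm)$ satisfies
$$C^{-1}t_k\ord(g)\leq\ord(g\circ f^k)\leq Ct_k\ord(g)\qquad\text{for all }g\neq0,$$
with $C$ independent of $k$. It follows that $\log t_{k+l}-\log t_k-\log t_l$ is bounded. Hence $\log t_k-k\log q$ is bounded for some $q\geq1$.

As $f$ is not invertible, $f^*$ has a kernel on $\fm/\fm^2$. For any $\ell\geq2$, the generalized kernel of $f^*$ on $\fm/\fm^\ell$ surjects onto its generalized kernel on $\fm/\fm^2$. So there is $g$ of order $1$ with $\ord(g\circ f^k)\geq\ell$ for large $k$. The sequence $t_k$ is therefore unbounded, and $q>1$.
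\end{proof}

\section{From countable to finite boundaries}\label{sect:finite}

This section contains no dynamics. It is devoted to the next theorem.

\begin{thm}\label{thm:finite}
Let $Y\to X$ be a modification with $Y$ klt, and $(c_i,D_i)$ a countable boundary on $Y$. There are rational numbers $a_i\geq0$, almost all zero, such that $(Y,\sum a_iD_i)$ is lc and $K_Y+\sum a_iD_i\sim_\QQ0$.
\end{thm}

Any finite list of linear conditions satisfied by $(c_i)$ is also satisfied by a finitely supported sequence. Log canonicity is an infinite list of conditions, and we reduce it in two stages. Bounded complements first give finitely many sequences such that each valuation is controlled by one of them. An induction on the dimension then gives a single sequence which is log canonical along one stratum. Inversion of adjunction spreads this property to all of $Y$.

\subsection{Finite approximations}

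\begin{definition}[Series and tests]
A \emph{series} on a model $F$ is the data $(\Theta;c_i,D_i)$ of an $\RR$-divisor $\Theta$ with $K_F+\Theta$ $\RR$-Cartier, of numbers $c_i>0$, and of $\QQ$-Cartier $\QQ$-divisors $D_i\geq0$. A \emph{test} is a real sequence $t=(t_i)$ with $\sum c_i|t_i|<\infty$. For a finite set $L$ of tests, $\cC(L)$ is the set of finitely supported sequences $a\geq0$ such that $\sum a_it_i=\sum c_it_i$ for all $t\in L$.
\end{definition}

We write $\Delta_a=\Theta+\sum a_iD_i$ and $A_a=A_{F,\Delta_a}$, and we set $A_\infty(v)=A_{F,\Theta}(v)-\sum c_iv(D_i)$.

\begin{lem}\label{lem:bary}
The set $\cC(L)$ is not empty.
\end{lem}

\begin{proof}
Let $x_i=(t_i)_{t\in L}\in\RR^L$, let $V$ be the span of the $x_i$, and let $K\subset V$ be the set of their finite non-negative combinations. Suppose that $x=\sum c_ix_i$ is not in the interior of $K$ in $V$. Then some non-zero linear form on $V$ is non-negative on $K$ and non-positive at $x$. As all $c_i$ are positive, it vanishes on every $x_i$, which is absurd.
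\end{proof}

\begin{definition}[Approximable series]
A series is \emph{approximable} if, for every finite set $L$ of tests, there is a finite subset $\cA\subset\cC(L)$ such that $\max_{a\in\cA}A_a(v)\geq0$ for all divisorial $v$.
\end{definition}

\begin{rem}\label{rem:approx}
The conditions $a_i=c_i$ for $i\leq k$ are given by $k$ tests. An approximable series therefore satisfies $A_\infty\geq0$. Approximability is unchanged when we pull the $D_i$ back to a modification and replace $\Theta$ by its crepant pull-back.
\end{rem}

\subsection{Inversion of adjunction}

\begin{definition}[Log canonical along a stratum]
A pair $(F,\Delta)$ is \emph{lc along a stratum} if, on some log resolution $W$ with crepant pull-back $\Delta_W$, either $\Delta_W^{>1}=0$ or some stratum of $\Delta_W^{=1}$ is disjoint from $\Delta_W^{>1}$.
\end{definition}

The same is then true on every higher log resolution: take a stratum lying over the given one. The next lemma is a numerical version of the theorems of Kawakita \cite{Kaw} and Hacon \cite{Hac}. It applies to any normal germ $X$.

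\begin{lem}\label{lem:inv}
Let $\pi:W\to X$ be a resolution, and $\Delta$ an $\RR$-divisor on $W$ with $K_W+\Delta\equiv0$ and $\pi_*\Delta\geq0$. If $(W,\Delta)$ is lc along a stratum, then it is lc.
\end{lem}

\begin{proof}
Suppose not. After passing to a log resolution and blowing up the stratum, $\Delta$ has snc support and $\Delta^{=1}=S+T$, where $S$ is prime and disjoint from $\Delta^{>1}$. Let $\Sigma$ be a component of $\Delta$ with coefficient $\sigma>1$. Choose an ideal $\fa\subset\OO$ with $\fa\OO_W=\OO_W(-G)$ and $-G$ ample. Put $p=\ord_SG$ and $J_\ell=\{g\in\OO:\ord_Sg\geq\ell\}$. Call an ideal $I$ \emph{admissible} if $I\subset J_p$ and $\fa\subset I+J_{p+1}$. For instance $\fa$ is admissible. Given an admissible $I$, we construct an admissible $I'$ with $\ord_\Sigma I'\geq\ord_\Sigma I+1$.

Let $\tau:W'\to W$ be a log resolution of $I$, $\Delta$ and $G$. Write $I\OO_{W'}=\OO_{W'}(-H)$ and $G'=\tau^*G$, and let $S'$ be the strict transform of $S$. Elements of $J_p$ restrict to sections of $\OO_{W'}(-pS')|_{S'}$, and the sections coming from $\fa$ also come from $I$. Hence $\ord_{S'}H=p$ and
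$$(H-pS')|_{S'}\leq(G'-pS')|_{S'}.$$
Choose $\varepsilon\in(0,1)$ with $\varepsilon\ord_\Sigma I\leq\sigma-1$. Then choose $\delta\in(0,1)$ so small that $-(K_W+\Delta-\delta T+\varepsilon G)$ is ample. Let $\Delta'$ be the crepant pull-back of $\Delta-\delta T$. The coefficients of $(\Delta'-S')|_{S'}$ are less than $1$. Set
$$\Xi=\Delta'+(1-\varepsilon)H+\varepsilon G'\qquad\text{and}\qquad I'=H^0(W',S'-\lfloor\Xi\rfloor).$$
The coefficient of $S'$ in $\Xi$ is $1+p$, and $\lfloor\Xi\rfloor-S'$ has effective push-forward to $X$. So $I'$ is an ideal contained in $J_p$. Moreover
$$\lfloor\Xi-(1+p)S'\rfloor|_{S'}\leq(G'-pS')|_{S'}.$$
Elements of $\fa$ therefore define sections of $\OO_{W'}(S'-\lfloor\Xi\rfloor)|_{S'}$. The divisor $-(K_{W'}+\Xi)$ is nef and big over $X$, so $H^1(W',-\lfloor\Xi\rfloor)=0$, and these sections lift to $I'$. Thus $I'$ is admissible. Finally $\ord_\Sigma I'\geq\lfloor\sigma+(1-\varepsilon)\ord_\Sigma I\rfloor\geq\ord_\Sigma I+1$.

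By lemma \ref{lem:mult}(3), we obtain admissible ideals inside arbitrarily high powers of $\fm$. By the Artin--Rees lemma, the image of $\fa$ in $J_p/J_{p+1}$ lies in $\bigcap_\ell\fm^\ell(J_p/J_{p+1})=0$. This contradicts $\ord_S\fa=p$.
\end{proof}

\subsection{Complements on a klt germ}

Here $(Y,y)$ is a klt germ of dimension at least $2$, with maximal ideal $\fn$ and completed local ring $\widehat\OO_y$. The first lemma uses the lifting of complements of Prokhorov and Shokurov \cite{PS}. See \cite{Has} for general analytic statements of this kind.

\begin{lem}\label{lem:compl}
There is an integer $N$ with the following property. Let $\Gamma_1,\dots,\Gamma_r$ be non-negative real combinations of effective $\QQ$-Cartier divisors. Suppose that a divisorial valuation $v$ centered at $y$ satisfies $v(\Gamma_j)>A_Y(v)$ for all $j$. Then there is $s\in\fn$ such that $(Y,\frac1N\dv s)$ is lc and has an lc place $S$, centered at $y$, with $\ord_S(\Gamma_j)>A_Y(S)$ for all $j$.
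\end{lem}

\begin{proof}
Let $N$ be a common multiple of the index of $K_Y$ and of the integer $N_0$ of (M3) in dimension $\dim Y-1$. After decreasing the $\Gamma_j$ slightly, we may write $m\Gamma_j=\dv(g_j)$. For large $M$, the ideal $\fb=(g_1,\dots,g_r)+\fn^M$ satisfies $v(\fb)>mA_Y(v)$, so $\lct(\fb)<1/m$. A Koll\'ar component $S\subset Y'$ computing this threshold satisfies the required inequalities.

Take a log resolution $\tau:W\to Y'$ and write $K_W+S_W+B=\tau^*(K_{Y'}+S)$. The divisor $B$ is exceptional, with coefficients less than $1$. Since $K_{Y'}+S\sim_\QQ A_Y(S)S$ is anti-ample, (M3) applies to $S$ and its different. Pulling the resulting complement back to $S_W$, we get $\Omega\geq B|_{S_W}$ with $(S_W,\Omega)$ lc and $N(K_{S_W}+\Omega)\sim0$. Set
$$\Lambda=-N(K_W+S_W)-\lfloor(N+1)B\rfloor.$$
If $b<1$ and $b\leq b'\in\frac1N\ZZ$, then $\lfloor(N+1)b\rfloor\leq Nb'$. So $N\Omega-\lfloor(N+1)B\rfloor|_{S_W}$ is an effective member of $\big|\Lambda|_{S_W}\big|$. We also have
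$$\Lambda-S_W=K_W+\{(N+1)B\}-(N+1)\tau^*(K_{Y'}+S).$$
By vanishing, this member is the restriction of some $G\in|\Lambda|$. The divisor $\Omega^+=S_W+\frac1N(\lfloor(N+1)B\rfloor+G)$ satisfies $N(K_W+\Omega^+)\sim0$, has effective push-forward to $Y$, and induces $\Omega$ on $S_W$. Hence $(W,\Omega^+)$ is lc along a stratum, and it is lc by lemma \ref{lem:inv}. The push-forward of $\Omega^+$ to $Y$ has the form $\frac1N\dv s$.
\end{proof}

A \emph{cylinder} in $\widehat\OO_y$ is the preimage of a constructible subset of some $\widehat\OO_y/\fn^M$. A decreasing sequence of non-empty cylinders has non-empty intersection. Indeed, the corresponding constructible subsets of $\Spec\CC[x_1,x_2,\dots]$ have a common point, and a non-zero $\CC$-algebra of countable dimension has a $\CC$-point. Consequently, a countable cover of a cylinder by cylinders has a finite subcover.

The next lemma is a form of the $\fn$-adic semicontinuity of thresholds, compare \cite{dFEM}. The middle part of the proof is a weak version of the summation formula of \cite{Mus}.

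\begin{lem}\label{lem:cyl}
Let $\Gamma$ be an effective $\RR$-Cartier divisor and $t>0$. The set $U$ of those $s\in\widehat\OO_y$ such that $(Y,\Gamma+t\dv s)$ is lc is a cylinder.
\end{lem}

Here log canonicity is understood on $\Spec\widehat\OO_y$, and $0\notin U$. It can be tested on the divisorial valuations centered at $y$. These valuations and their log discrepancies are unchanged by completion.

\begin{proof}
Let $U_M$ be the set of $s$ such that $v(\Gamma)+t\,v\big((s)+\fn^M\big)\leq A_Y(v)$ for all such $v$. These sets decrease, and their intersection is $U$. Each $U_M$ is a cylinder. To see this, take a log resolution of the family of $\fn$-primary ideals $(s)+\fn^M$ over an irreducible subvariety of $\widehat\OO_y/\fn^M$. By generic smoothness it resolves the members over a dense open set, with constant numerical data. Constructibility follows by Noetherian induction.

Let $M$ be large and let $s\in U_M$ be convergent and non-zero. Put $\fa=(s)$ and $\fb=\fn^M$, and fix $\eta<1$ close to $1$. The pair defined by $\eta\Gamma$ and $(\fa+\fb)^{\eta t}$ is klt. Take a log resolution $W$ of $\Gamma$, $\fa$, $\fb$ and $\fa+\fb$. For $\lambda\in[0,\eta t]$, let $Z_\lambda$ be the union of the prime divisors $E\subset W$ with
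$$A_{Y,\eta\Gamma}(E)\leq\lambda\ord_E\fa+(\eta t-\lambda)\ord_E\fb.$$
Each such $E$ satisfies $\ord_E\fa\neq\ord_E\fb$. Call it positive or negative according to the sign of $\ord_E\fa-\ord_E\fb$. Since $\fa+\fb$ is invertible on $W$, divisors of opposite signs are disjoint. By the connectedness lemma, all components of $Z_\lambda$ have the same sign.

Suppose that no $Z_\lambda$ is empty. The two signs then split $[0,\eta t]$ into two disjoint closed sets. The sign is negative at $0$ and positive at $\eta t$, which is absurd. So some $Z_\lambda$ is empty. For this $\lambda$ we have $M(\eta t-\lambda)<\lct(\fn)$, and $(Y,\eta\Gamma+\lambda\dv s)$ is klt. Letting $\eta$ tend to $1$, we see that
$$\Big(Y,\big(1-\tfrac{\lct(\fn)}{tM}\big)(\Gamma+t\dv s)\Big)\quad\text{is lc.}$$
The coefficients of $\Gamma+t\dv s$ lie in a set which is independent of $s$ and satisfies the descending chain condition. By (M4) there is $M$ such that every non-zero convergent $s\in U_M$ is in $U$.

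Finally let $s\in U_M$ be arbitrary. For $M'\geq M$, choose a non-zero convergent $s'$ congruent to $s$ modulo $\fn^{M'}$. Then $s'\in U\subset U_{M'}$, hence $s\in U_{M'}$. Thus $U_M=U$.
\end{proof}

\subsection{Approximability}

\begin{prop}\label{prop:approx}
If $(c_i,D_i)$ is a countable boundary on $Y$, the series $(0;c_i,D_i)$ is approximable.
\end{prop}

\begin{proof}
Fix a finite set $L$ of tests and a closed point $y\in Y_0$. Let $N$ be given by lemma \ref{lem:compl}, and let $U$ be the cylinder of those $s\in\widehat\OO_y$ such that $(Y,\frac1N\dv s)$ is lc. Let $\mathbb K\subset\RR$ be the countable field generated by the numbers $t_i$ and $\sum c_it_i$, for $t\in L$.

\smallskip\noindent\emph{Step 1: for each $s\in U$, there is $a\in\cC(L)$ with entries in $\mathbb K$ such that $A_a\geq0$ on all lc places of $(Y,\frac1N\dv s)$.}

Fix a log resolution of this pair over $\Spec\widehat\OO_y$. The lc places lie in finitely many cones of monomial valuations $v_\beta$, $\beta\in\RR_{\geq0}^r$, one cone for each stratum of the coefficient-one part. On such a cone $A_Y(v_\beta)=\langle\beta,q\rangle$ for some vector $q$. Also $v_\beta(D_i)$ is the minimum of $\langle\beta,\cdot\rangle$ on the Newton polyhedron $\mathcal N_i\subset\RR^r_{\geq0}$ of $D_i$ along the stratum. For every $k$ we have
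$$\sum_{i\leq k}c_iv_\beta(D_i)\leq\langle\beta,q\rangle.$$
To check this, complete the equations of the stratum to coordinates at one of its closed points, and give the new coordinates small positive weights. For rational weights this gives divisorial valuations centered at $y$, to which the hypothesis applies. Then pass to the limit.

These inequalities say that $q\in\sum_{i\leq k}c_i\mathcal N_i$ for every $k$. By a diagonal argument there are $p_i\in\mathcal N_i$ with $\sum_{i\geq1}c_ip_i\leq q$ in each coordinate. The coordinates of $(p_i)$ are tests, and we add them to $L$, for all the cones. Lemma \ref{lem:bary} gives $a\in\cC(L)$ such that, on each cone,
$$v_\beta(\Delta_a)\leq\Big\langle\beta,\sum a_ip_i\Big\rangle\leq\langle\beta,q\rangle.$$
Among sequences with a given finite support, the condition $A_a\geq0$ on these cones amounts to finitely many rational linear inequalities. Its solutions in $\cC(L)$ form a non-empty polyhedron defined over $\mathbb K$, which has a $\mathbb K$-point.

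\smallskip\noindent\emph{Step 2: there is a finite set $\cA_y\subset\cC(L)$ such that $\max_{a\in\cA_y}A_a(v)\geq0$ for all divisorial $v$ centered at $y$.}

For $a\in\cC(L)$ with entries in $\mathbb K$ and $\varepsilon\in(0,1)\cap\QQ$, let $U_{a,\varepsilon}$ be the set of $s$ such that $(Y,\frac{1-\varepsilon}N\dv s+\varepsilon\Delta_a)$ is lc. It is a cylinder by lemma \ref{lem:cyl}. If $s$ and $a$ are as in step 1, a common log resolution of $s$ and $\Delta_a$ shows that $s\in U_{a,\varepsilon}$ for small $\varepsilon$. So these countably many cylinders cover $U$. Extract a finite subcover, and let $\cA_y$ be the set of sequences occurring in it.

If step 2 failed for $\cA_y$, lemma \ref{lem:compl} would give $s\in U$ with an lc place $S$ such that $A_a(S)<0$ for all $a\in\cA_y$. This $s$ would belong to no member of the subcover, a contradiction.

\smallskip\noindent\emph{Step 3: conclusion.} Take a log resolution of the $\Delta_a$, $a\in\cA_y$. Call a stratum bad if its cone contains a valuation on which all these $A_a$ are negative. A bad stratum does not meet the fibre over $y$, since otherwise the perturbation of step 1 would contradict step 2. The images of the bad strata thus form a closed set $Z_y$ which misses $y$. By \eqref{eq:retr}, we have $\max_{a\in\cA_y}A_a(v)\geq0$ whenever the center of $v$ is not contained in $Z_y$. Finitely many of the open sets $Y\setminus Z_y$ cover $Y_0$, and the union of the corresponding $\cA_y$ is the required set.
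\end{proof}

\subsection{Descent to a stratum}

\begin{prop}\label{prop:stratum}
Let $(\Theta;c_i,D_i)$ be an approximable series on a smooth model $F$, with $\sum c_i\|[D_i]\|<\infty$. For every finite set $L$ of tests, there is $a\in\cC(L)$ such that $(F,\Delta_a)$ is lc along a stratum.
\end{prop}

\begin{proof}
We argue by induction on $\dim F$. Dimension $0$ is lemma \ref{lem:bary}. By remark \ref{rem:approx} we have $A_\infty\geq0$, so $\sum c_iv(D_i)$ is finite for each divisorial $v$. By lemma \ref{lem:mult}(2), the sequence $(\mu(D_i))$ is a test.

Suppose first that $A_\infty\geq\delta A_F$ for some $\delta>0$. Choose $k$ with $\sum_{i>k}c_i\mu(D_i)\leq\delta$. By lemma \ref{lem:bary} there is $a\in\cC(L)$ with $a_i=c_i$ for $i\leq k$ and $\sum_{i>k}a_i\mu(D_i)\leq\delta$. Lemma \ref{lem:mult}(1) gives $A_a\geq A_\infty-\delta A_F\geq0$, and we are done.

We may therefore assume that there are divisorial valuations $v_k$ with $A_F(v_k)=1$ and $A_\infty(v_k)\to0$.

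\smallskip\noindent\emph{Step 1: a monomial valuation.} By lemma \ref{lem:mult}(1), the sequence $v_k(g)$ is bounded for each non-zero rational function $g$. Let $u$ be the limit of the $v_k$ along a non-principal ultrafilter. It is a real valuation with a center on $F$. By semicontinuity, and by dominated convergence since $v_k(D_i)\leq\mu(D_i)$, we have
$$A_F(u)\leq1=u(\Theta)+\sum c_iu(D_i).$$
In particular $u$ is not trivial. Approximability for the test $(u(D_i))$ gives a finite set $\cA$ such that $u(\Delta_a)=1$ for all $a\in\cA$, and $\max_{a\in\cA}A_a\geq0$. Let $\rho$ be the retraction attached to a log resolution of these $\Delta_a$. The last inequality extends by continuity to its monomial valuations, so
$$A_F(\rho u)\geq\min_{a\in\cA}\rho u(\Delta_a)=1\geq A_F(u).$$
By \eqref{eq:retr}, $u=\rho u$ is monomial and $A_F(u)=1$.

We replace $F$ by a modification as in remark \ref{rem:approx}. By \cite[Lemma 3.6]{JM}, we may then assume that $u$ is monomial along a component $F_1$ of $E_1\cap\dots\cap E_r$, where $E=\sum E_j$ is snc and $r\geq1$, with weights $\alpha\in\RR^r_{>0}$ linearly independent over $\QQ$.

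\smallskip\noindent\emph{Step 2: leading exponents.} Let $D$ be a prime divisor on $F$. Expand its local equation along $F_1$ in the equations of the $E_j$. A unique exponent $\nu(D)\in\ZZ_{\geq0}^r$ minimizes $\langle\alpha,\cdot\rangle$. Its coefficient is a non-zero section of $\OO_F(D-\sum\nu_j(D)E_j)|_{F_1}$, whose divisor we call $D^\flat$. Extend $\nu$ and $\flat$ by linearity. Since $u(D_i)=\langle\alpha,\nu(D_i)\rangle$, the sequences $(\nu_j(D_i))_i$ are tests. Call $L_\nu$ this set of $r$ tests, and put $p=\nu(\Theta)+\sum c_i\nu(D_i)$ and $\one=(1,\dots,1)$.

We claim that $p=\one$. Step 1 gives $\langle\alpha,p\rangle=\langle\alpha,\one\rangle$. Let $\cA\subset\cC(L_\nu)$ be given by approximability. For $\beta$ close to $\alpha$, the monomial valuation $v_\beta$ satisfies $v_\beta(\Delta_a)=\langle\beta,p\rangle$ for all $a\in\cA$. Hence $\langle\beta,p\rangle\leq A_F(v_\beta)=\langle\beta,\one\rangle$ for all $\beta$ near $\alpha$, with equality at $\alpha$. This proves the claim. Thus $\nu(\Delta_a)=\one$ for every $a\in\cC(L_\nu)$.

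\smallskip\noindent\emph{Step 3: adjunction.} Consider finitely many $a\in\cC(L_\nu)$. Choose a regular projective subdivision of $\RR^r_{\geq0}$ such that, on the maximal cone containing $\alpha$, we have $v_\beta(D)=\langle\beta,\nu(D)\rangle$ for each prime component $D$ of $E$ and of these $\Delta_a$. Let $F^+\to F$ be the corresponding toroidal modification of $(F,E)$. The stratum of this cone over $F_1$ is isomorphic to $F_1$. As $\nu(\Delta_a-E)=0$, the pull-back of $\Delta_a-E$ has no component containing this stratum, and it restricts there to $\Delta_a^\flat$. So the stratum is cut out by $r$ components of coefficient one in the crepant pull-back of $\Delta_a$, and adjunction to it gives the pair $(F_1,\Delta_a^\flat)$.

Let $W\to F^+$ be a log resolution of these pairs which is an isomorphism over the generic point of the stratum. We can arrange that its strict transform $W_1$ dominates any prescribed modification of $F_1$. Then $W_1$ is a stratum of $\Delta_{a,W}^{=1}$, and the other components of $\Delta_{a,W}$ restrict to the crepant pull-back of $\Delta_a^\flat$, with the same coefficients. This has two consequences.
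\begin{itemize}
\item[(i)] For each prime divisor $G$ over $F_1$, either its log discrepancies for the pairs $(F_1,\Delta_a^\flat)$ are all $1$, or there is a prime divisor $\widetilde G$ over $F$ such that they equal $A_a(\widetilde G)$ for all the $a$ considered.
\item[(ii)] If $(F_1,\Delta_a^\flat)$ is lc along a stratum, then so is $(F,\Delta_a)$.
\end{itemize}

\smallskip\noindent\emph{Step 4: induction.} By (i), applied after adding $L_\nu$ to any given set of tests, the series $(\Theta^\flat;c_i,D_i^\flat)$ on $F_1$ is approximable. Moreover $[D_i^\flat]=[D_i-\sum_j\nu_j(D_i)E_j]|_{F_1}$, so $\sum c_i\|[D_i^\flat]\|<\infty$. By induction there is $a\in\cC(L\cup L_\nu)$ such that $(F_1,\Delta_a^\flat)$ is lc along a stratum. We conclude by (ii).
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:finite}]
The series $(0;c_i,D_i)$ is approximable by proposition \ref{prop:approx}, and so is its pull-back to a resolution $W$ of $Y$. Let $L$ consist of the coordinates of $[D_i]$ in a basis of $N^1(Y)$. Proposition \ref{prop:stratum} gives $a\in\cC(L)$ such that $(Y,\sum a_iD_i)$ is lc along a stratum. By the choice of $L$ we have $K_Y+\sum a_iD_i\equiv0$. Lemma \ref{lem:inv}, applied to $W\to X$, shows that the pair is lc.

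Among non-negative sequences with the same finite support, log canonicity and numerical triviality define a rational polyhedron. We may thus take $a$ rational, and (M5) gives $K_Y+\sum a_iD_i\sim_\QQ0$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Germs}

\begin{proof}[Proof of theorem \ref{thm:A}]
In case (2), theorem \ref{thm:B} shows that $(X,0)$ is of klt type or that $f$ is superattracting. So we may assume (1). By theorems \ref{thm:series} and \ref{thm:finite}, the modification $\pi:Y\to X$ carries an effective $\QQ$-divisor $\Gamma$ with $(Y,\Gamma)$ lc and $K_Y+\Gamma\sim_\QQ0$. Set $\Delta=\pi_*\Gamma$. Then $K_X+\Delta\sim_\QQ0$ and $K_Y+\Gamma=\pi^*(K_X+\Delta)$, so $(X,\Delta)$ is lc.
\end{proof}

\begin{rem}
The divisor $\Delta$ just constructed is a finite combination of the $f^j_*R_f$. If $f$ is superattracting and \'etale in codimension one, then $\Delta=0$, so $X$ is $\QQ$-Gorenstein and lc. For isolated singularities this is the theorem of \cite{Zha2}.
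\end{rem}

\subsection{Projective varieties}

\begin{proof}[Proof of theorem \ref{thm:C}]
Let $f$ be the endomorphism, $d$ its degree, $P=d^{-1}f_*$ and $n=\dim X\geq1$. Choose $H$ ample and $\varepsilon>0$ with $f^*H-(1+\varepsilon)H$ nef. By \cite{BCHM}, there is a modification $\pi:Y\to X$ with $Y$ $\QQ$-factorial and klt, and $K_Y$ nef over $X$. We first repeat the construction of section \ref{sect:series}.

Take $K_X=\dv(\omega)$ for a rational form $\omega$, and an effective Cartier divisor $G\geq K_X$. Set $\Delta_0=G-K_X$ and define $\Delta_k$ as in lemma \ref{lem:average}. The push-forward by $f$ of a Cartier divisor is Cartier, by taking norms. The computation of that lemma gives
$$K_X+\Delta_k\sim_\QQ P^kG\qquad\text{and}\qquad A_{X,\Delta_k}(v)=d^{-k}\sum_j\big(A_\omega(w_j)-w_j(G)\big).$$
Choose $G'\in|mH|$ so large that $G'\geq G+\Delta_0+R_f$ and $A_\omega(w)-w(G)\geq-w(G')$ for all $w$. Then $A_{X,\Delta_k}(v)\geq-v(P^kG')$, and
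$$P^kG'\cdot H^{n-1}=m\,d^{-k}\,H\cdot\big((f^k)^*H\big)^{n-1}\leq m(1+\varepsilon)^{-k}H^n.$$
The class of an effective $\QQ$-Cartier divisor is bounded by a constant times its degree. Hence the pull-back of $P^kG'$ to any fixed modification has exponentially small degree. So $v(P^kG')\to0$ for each $v$, and all divisors between $0$ and $\pi^*P^kG'$ have exponentially small classes. The limit argument in the proof of theorem \ref{thm:series} now gives $c_i>0$ and $D_i\geq0$ on $Y$ such that the partial sums of $\sum c_iD_i$ are lc, and $\sum c_i[D_i]$ converges absolutely to $-[K_Y]$.

Let $H_Y$ be ample on $Y$, let $p:\widehat Y\to Y$ be the total space of $\OO_Y(-H_Y)$, and let $Z$ be the zero section. Then $\widehat Y$ is a klt modification of the normal affine cone over $(Y,H_Y)$, with fibre $Z$ over the vertex, and $K_{\widehat Y}+Z\sim p^*K_Y$. The pairs $(1,Z)$ and $(c_i,p^*D_i)$ form a countable boundary on $\widehat Y$. Theorem \ref{thm:finite} gives an lc pair $(\widehat Y,a_0Z+\sum a_ip^*D_i)$ whose log canonical class is $\QQ$-linearly trivial near $Z$. Therefore $a_0\leq1$, the pair $(Y,\sum a_iD_i)$ is lc, and restriction to $Z$ gives
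$$K_Y+\sum a_iD_i+(1-a_0)H_Y\sim_\QQ0.$$
Add to $\sum a_iD_i$ a general effective $\QQ$-divisor which is $\QQ$-linearly equivalent to $(1-a_0)H_Y$. The push-forward of this sum to $X$ is the required $\Delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bir} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BdFF} S. Boucksom, T. de Fernex, C. Favre, \emph{The volume of an isolated singularity}, Duke Math. J. 161 (2012).
\bibitem{BG} A. Broustet, Y. Gongyo, \emph{Remarks on log Calabi--Yau structure of varieties admitting polarized endomorphisms}, Taiwanese J. Math. 21 (2017).
\bibitem{BH} A. Broustet, A. H\"oring, \emph{Singularities of varieties admitting an endomorphism}, Math. Ann. 360 (2014).
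\bibitem{dFEI} T. de Fernex, L. Ein, S. Ishii, \emph{Divisorial valuations via arcs}, Publ. RIMS 44 (2008).
\bibitem{dFEM} T. de Fernex, L. Ein, M. Musta\c{t}\u{a}, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. 152 (2010).
\bibitem{FR} C. Favre, M. Ruggiero, \emph{Normal surface singularities admitting contracting automorphisms}, Ann. Fac. Sci. Toulouse Math. 23 (2014).
\bibitem{Fuj1} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.
\bibitem{Fuj2} O. Fujino, \emph{ACC for log canonical thresholds for complex analytic spaces}, arXiv:2208.11872.
\bibitem{Fuj3} O. Fujino, \emph{On finiteness of relative log pluricanonical representations}, arXiv:2506.00760.
\bibitem{FG} O. Fujino, Y. Gongyo, \emph{On canonical bundle formulas and subadjunctions}, Michigan Math. J. 61 (2012).
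\bibitem{GR} W. Gignac, M. Ruggiero, \emph{Local dynamics of non-invertible maps near normal surface singularities}, Mem. Amer. Math. Soc. 272 (2021).
\bibitem{Gon} Y. Gongyo, \emph{Abundance theorem for numerically trivial log canonical divisors of semi-log canonical pairs}, J. Algebraic Geom. 22 (2013).
\bibitem{Hac} C. Hacon, \emph{On the log canonical inversion of adjunction}, Proc. Edinb. Math. Soc. 57 (2014).
\bibitem{HMX} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem{Has} K. Hashizume, \emph{On generalized canonical bundle formula and boundedness of complements in complex analytic setting}, arXiv:2603.17485.
\bibitem{Izu} S. Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. RIMS 21 (1985).
\bibitem{JM} M. Jonsson, M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
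\bibitem{Kaw} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Mor} K. Morvan, \emph{Singularities admitting contracting automorphisms}, arXiv:2412.11583.
\bibitem{Mus} M. Musta\c{t}\u{a}, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{Nak} N. Nakayama, \emph{The lower semi-continuity of the plurigenera of complex varieties}, Adv. Stud. Pure Math. 10 (1987).
\bibitem{PS} Yu. Prokhorov, V. Shokurov, \emph{The first main theorem on complements: from global to local}, Izv. Math. 65 (2001).
\bibitem{Ree} D. Rees, \emph{Izumi's theorem}, in Commutative algebra, MSRI Publ. 15, Springer, 1989.
\bibitem{Wah} J. Wahl, \emph{A characteristic number for links of surface singularities}, J. Amer. Math. Soc. 3 (1990).
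\bibitem{Xu1} C. Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).
\bibitem{Xu2} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
\bibitem{Yos1} S. Yoshikawa, \emph{Singularities of non-$\QQ$-Gorenstein varieties admitting a polarized endomorphism}, Int. Math. Res. Not. (2022).
\bibitem{Yos2} S. Yoshikawa, \emph{Construction of log Calabi--Yau boundaries from int-amplified endomorphisms}, arXiv:2610.09437.
\bibitem{Zha1} Y. Zhang, \emph{On the volume of isolated singularities}, Compos. Math. 150 (2014).
\bibitem{Zha2} Y. Zhang, \emph{On isolated singularities with a noninvertible finite endomorphism}, arXiv:1510.02731.

\end{thebibliography}

\end{document}
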